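# Non-Uniformly Hyperbolic Horseshoes beyond the Palis–Yoccoz Range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the unfolding of a quadratic heteroclinic tangency between two periodic orbits of a surface horseshoe with transverse dimensions $d_s^0,d_u^0$. Palis and Yoccoz showed that most parameters give a non-uniformly hyperbolic horseshoe, under a restriction which, for area-preserving maps, keeps the dimension of the horseshoe below $6/5$. For a $C^\infty$ open and dense set of tangencies, we replace their restriction by $d_s^0+d_u^0+\max(d_s^0,d_u^0)<2$, so that $6/5$ becomes $4/3$. We also prove that the stable and unstable sets have the Hausdorff dimension which they conjectured. In their original range, this second result needs no genericity. The main new tool is a bound of Furstenberg type for all affine intersections of the stable and unstable Cantor sets of a generic horseshoe.

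## 1. Introduction

### 1.1 The Context

Unfolding a tangency can produce infinitely many sinks [N]. One therefore asks what happens for a set of parameters of full density at the bifurcation. If the horseshoe has dimension less than one, the answer is uniform hyperbolicity [NP], [PT]. Above dimension one this fails [PY1], [MY].

Palis and Yoccoz [PY] treated dimensions slightly above one, under the hypothesis (H4) recalled below. For most parameters they constructed geometric invariant measures with non-zero exponents, and proved that the stable and unstable sets have zero area. They suggested that these sets might have dimensions exactly $1+d_s$ and $1+d_u$, where $d_s,d_u$ are the transverse dimensions of two laminations produced by their construction.

Matheus and Palis [MP] proved that both dimensions are less than $2$. Matheus, Palis and Yoccoz [MPY] obtained the exact values in about three percent of the region (H4), under an additional condition on eigenvalues. For area-preserving maps, their result covers dimensions below $22/21$. We know of no earlier weakening of (H4).

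Our argument links this problem to Furstenberg's slicing conjecture [F], proved by Shmerkin [Sh] and Wu [W]. Those results, and their recent non-homogeneous extension [SU], concern affine Cantor sets. We need a version for nonlinear ones, which we prove for generic horseshoes by a different method.

### 1.2 The Setting and the Main Result

Let $f$ be a $C^\infty$ diffeomorphism of a compact surface, with a horseshoe $K$. As in [PY], we assume:

**(H1)** $p_s,p_u\in K$ are periodic points on different orbits;

**(H2)** $W^s(p_s)$ and $W^u(p_u)$ are quadratically tangent at a point $q\notin K$;

**(H3)** $K\cup\mathcal O(q)$ is the maximal invariant set of one of its neighbourhoods.

For $g$ in a small neighbourhood $\mathcal U$ of $f$, let $\Lambda_g$ be the maximal invariant set of the neighbourhood in (H3), and let $K_g$ be the continuation of $K$. The tangency persists on a hypersurface $\mathcal U_0$, and gives two transverse intersections on one side $\mathcal U_+$ of it. A property holds for *most* $g\in\mathcal U_+$ if, in every smooth family $(g_t)$ crossing $\mathcal U_0$ transversally into $\mathcal U_+$ at $t=0$, it holds on a set of $t>0$ of density one at $0$.

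Let $d_s^0,d_u^0$ be the transverse dimensions of $W^s(K)$, $W^u(K)$. Put
$$D=d_s^0+d_u^0,\qquad d_*=\max(d_s^0,d_u^0).$$
We assume $D\ge1$. The hypothesis of [PY] and ours are, respectively,

**(H4)** $\quad D^2+d_*^2<D+d_*$,

**(H4′)** $\quad D+d_*<2$.

The first implies the second, since $(D+d_*)^2\le2(D^2+d_*^2)$. When $d_s^0=d_u^0$, they read $D<6/5$ and $D<4/3$.

Stable and unstable manifolds carry canonical affine structures (Subsection 3.1). For $p\in K$, let $X_p,Y_p\subset\mathbb R$ be the sets $K\cap W^u_{\rm loc}(p)$ and $K\cap W^s_{\rm loc}(p)$ in affine coordinates. The *slicing exponent* is
$$\sigma(f)=\sup\ HD\big(X_p\cap\alpha(Y_{p'})\big),$$
the supremum being over $p,p'\in K$ and invertible affine maps $\alpha$. Consider the condition

**(H5)** $\quad\sigma(f)+d_*<1$.

**Main Theorem.** *Assume (H1), (H2), (H3) and (H4′).*

*(a) Condition (H5) holds on an open and dense subset of $\mathcal U_0$. The same is true within the class of area-preserving diffeomorphisms.*

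*(b) If $f$ satisfies (H4) or (H5), then for most $g\in\mathcal U_+$ the set $\Lambda_g$ is a non-uniformly hyperbolic horseshoe, and*
$$HD(W^s(\Lambda_g))=1+d_s(g),\qquad HD(W^u(\Lambda_g))=1+d_u(g).$$

Theorem 4, at the end of the paper, spells out part (b). We do not treat those $f$ for which both (H4) and (H5) fail.

### 1.3 A Guide to the Following Sections

The construction of [PY] works as long as no short orbit segment leads from the critical locus back to it. Such a segment is called bicritical, and it imposes two conditions on the parameter. If these were independent, a first moment count would lead to (H4′). We claim no novelty for this heuristic; compare the survey [Ma] and [PY, 9.8], where the lack of an independence estimate is pointed out.

Our observation is that, locally, the two conditions place the parameter in a copy of some $X_p$ and in a copy of some $Y_{p'}$. Independence thus becomes a slicing problem.

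Section 2 states what we use from [PY]. Section 3 solves the slicing problem for generic horseshoes. Section 4 transfers the estimate to parameter space. Section 5 deduces a parameter selection, which replaces Section 9 of [PY]. Section 6 computes the dimensions, using Yomdin's reparametrization method [Y] and a distortion estimate proved in Appendix A.

## 2. Classes of Affine-like Iterates

Numbered references to [PY] follow the arXiv version of April 2006. Every statement about vertical strips has a time-symmetric version for horizontal ones, which we use freely.

### 2.1 Notation

Fix a transverse family $(g_t)$, normalized as in [PY, 4.2]. Our hypotheses are open (for (H5), see Corollary 1), so we may suppose $g_0=f$.

Fix Markov rectangles $R_a$ with coordinates $(x,y)$, none of which meets both periodic orbits. The *folding map* $G=g^{N_0}$ sends a parabolic tongue $L_u$ onto a tongue $L_s$. Let $\widehat R$ be the union of the rectangles and the intermediate tongues. Let $W^s(\Lambda,\widehat R)$ be the set of points whose forward orbit stays in $\widehat R$.

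We use constants $\beta>1$ and $\kappa>0$, and then
$$0<\varepsilon_0\ll\eta\ll\tau\ll\min(\kappa,\beta-1).$$
Constants $C,c>0$ do not depend on $\varepsilon_0,\eta,\tau$.

The starting interval is $I_0=[\varepsilon_0,2\varepsilon_0]$, and $\varepsilon_{m+1}=\varepsilon_m^{1+\tau}$. An interval $\widetilde I$ of level $m$ has length $\varepsilon_m$. If it is regular, in the sense defined below, it is cut into $[\varepsilon_m^{-\tau}]$ *candidates* $I$ of level $m+1$.

To $I_0$ and to each candidate $I$, [PY] attaches a class $\mathcal R(I)$ of triples $(P,Q,n)$. For $t\in I$, the map $g_t^n$ sends the vertical strip $P$ onto the horizontal strip $Q$, and is given implicitly by
$$x_0=A(y_0,x_1),\qquad y_1=B(y_0,x_1).$$
Thus $P$ is foliated by curves labelled by $x_1$, and $Q$ by curves labelled by $y_0$. The widths are $|P|=\max|A_x|$ and $|Q|=\max|B_y|$. We put $\|P\|_I=\max_{t\in I}|P|$.

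The class $\mathcal R(I_0)$ consists of the elements $(P_W,Q_W,n)$ given by the admissible words $W$ of the Markov partition. Among them, $(P_s,Q_s,n_s)$ and $(P_u,Q_u,n_u)$ are the longest such that $L_s\subset P_s$, respectively $L_u\subset Q_u$, throughout $I_0$. One has $|P_s|\asymp|Q_u|\asymp\varepsilon_0$.

The classes increase as $I$ shrinks. They are generated by simple composition, written $*$, and by *parabolic composition* $F_1\circ G\circ F_0$. The latter is allowed when a transversality relation $Q_0\pitchfork_IP_1$ holds.

A *child* of $P$ is a maximal strip of $\mathcal R(I)$ strictly inside $P$. It is *simple* if it is obtained by adding one Markov transition. An *$I$-decomposition* of $P$ is a finite family of disjoint substrips from $\mathcal R(I)$ which covers $P\cap W^s(\Lambda,\widehat R)$.

Strips $Q\subset Q_u$ and $P\subset P_s$ are *$I$-separated* if $G(Q)\cap P=\emptyset$ throughout $I$. A strip $Q$ is *$I$-transverse* in either of two cases:

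- it misses $Q_u$;
- it lies in $Q_u$, and $P_s$ has an $I$-decomposition each of whose members is $I$-transverse to $Q$ or $I$-separated from it.

Otherwise $Q$ is *$I$-critical*. An element is *$I$-bicritical* if both its strips are $I$-critical. The interval $I$ is *regular* if every $I$-bicritical element satisfies $\|P\|_I,\|Q\|_I<|I|^\beta$. A parameter is *regular* if it lies in a regular interval $I_m$ of every level $m$.

### 2.2 Known Properties

The following facts come from Sections 3–8 of [PY], where (H4) plays no role.

**(F1)** ((R2), (3.12), Propositions 1 and 13.) The elements satisfy a uniform cone condition. The functions $A_{yy}$, $B_{xx}$ and the first derivatives of $\log|A_x|$, $\log|B_y|$ are uniformly bounded. Vertical strips are nested or disjoint. Widths multiply under $*$, up to a bounded factor. Moreover $|P|,|Q|\le C\exp(-n^\gamma)$, with a fixed $\gamma>0$.

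**(F2)** (Propositions 20 and 21, (8.47).) A strip $P$ has at most $|I|^{-c_0\eta}$ children, where $c_0=c_0(\beta)$. Each non-simple child satisfies $|P'|\le\varepsilon_0^{1/2}|P|$. At most $\zeta^{-c_0\eta}$ of them satisfy $|P'|\ge\zeta|P|$ for some $t\in I$.

**(F3)** (Subsections 3.5, 5.4, 8.3.2, and (7.80), (7.81).) To $Q\subset Q_u$ and $P\subset P_s$ is attached a function $\Gamma(y,x)$, denoted $\overline C$ in [PY]. It is positive exactly when the $G$-image of the curve $y$ of $Q$ misses the curve $x$ of $P$. It depends only on these two curves, and is strictly monotone for the natural order on each family of curves. One has
$$|\Gamma_x|\asymp|P|,\quad|\Gamma_y|\asymp|Q|,\quad|\Gamma_{xx}|\le C|P|,\quad|\Gamma_{yy}|\le C|Q|.$$
We write $\delta(Q,P)=\min(-\Gamma)$ and $\delta_{LR}(Q,P)=\max(-\Gamma)$.

**(F4)** (Subsection 5.4, (R7), Propositions 2 and 9.) If $\delta(Q,P)\ge2\max(|I|,|P|^{1-\eta},|Q|^{1-\eta})$ on $I$, then $Q\pitchfork_IP$. Conversely, $Q\pitchfork_IP$ implies $\delta(Q,P)\ge c(|P|^{1-\eta}+|Q|^{1-\eta})$ on $I$. The relation passes to substrips and subintervals. If $Q'\subset Q\subset Q_u$, $Q'\pitchfork_IP$ and $2\|Q\|_I^{1-\eta}\le|I|$, then $Q\pitchfork_IP$.

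**(F5)** (Subsection 5.6, Propositions 2 and 3, Corollary 3.) A strip containing an $I$-critical strip is $I$-critical. An $I$-critical strip of $\mathcal R(\widetilde I)$ is $\widetilde I$-critical. If $(P,Q,n)\in\mathcal R(I)$ and $Q$ is $I$-transverse, the children of $P$ form an $I$-decomposition of $P$.

**(F6)** (Corollary 11, Proposition 17.) Suppose that each of $Q\subset Q_u$, $P\subset P_s$ is $I$-critical or is a child of an $I$-critical strip. All strictly larger strips are then critical, so conditions $(*u)$, $(*s)$ of [PY] hold. Consequently $|\partial_t\Gamma+1|\le C\varepsilon_0^{1/2}$ on $I$. Also, if $\|P\|_I\ge|I|^2$, then $|P|\asymp\|P\|_I$ throughout $I$.

**(F7)** (Theorem 1, (6.72).) Let $I$ be a candidate in $\widetilde I$, and let $(P,Q,n)\in\mathcal R(I)\setminus\mathcal R(\widetilde I)$. This element is an allowed parabolic composition. There is $(P_0,Q_0,n_0)\in\mathcal R(\widetilde I)$ such that $P\subset P_0$, the strip $Q_0$ is $\widetilde I$-critical, and $|P|\le|\widetilde I|^{1/2}|P_0|$ on $I$.

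**(F8)** (Proposition 23.) If $\widetilde I$ is regular, $Q$ is $\widetilde I$-critical and $\|Q\|_{\widetilde I}\le|\widetilde I|^{1+2\tau}$, then $Q$ is $I$-critical for at most $|\widetilde I|^{-\tau d_s^0-C\eta}$ candidates $I\subset\widetilde I$.

We record a consequence, which is a variant of [PY, Proposition 22]. For $P'\subset P$, put $[P':P]=\max_{t\in I}|P'|/|P|$.

**Lemma 1.** *(i) Given $a>0$, if $\eta$ and $\varepsilon_0$ are small, the sum of $[P':P]^a$ over the non-simple children of $P$ is at most $\varepsilon_0^{a/4}$.*

*(ii) The sum of $[P':P]^{d_s^0+\kappa}$ over all strips $P'\subset P$ of $\mathcal R(I)$ is at most $C$.*

*Proof.* For (i), group the ratios dyadically and use (F2), with $c_0\eta\le a/4$.

For (ii), put $a=d_s^0+\kappa$. The sum $\sum_W\|P_W\|_{I_0}^a$ is bounded as $\varepsilon_0\to0$, because $a>d_s^0$. A chain of children from $P$ to $P'$ with $j$ non-simple steps has $j+1$ runs of simple steps, possibly empty. By (F1) and (i), these chains contribute at most $C^{j+1}\varepsilon_0^{ja/4}$. Sum over $j$. $\square$

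## 3. The Slicing Exponent

### 3.1 Affine Structures

Local invariant manifolds are taken to cross their rectangle. An affine coordinate on $W^u_{\rm loc}(p)$ is obtained by integrating, with respect to arc length, the density
$$z\mapsto\prod_{m\ge0}\frac{\|Df^{-1}|E^u(f^{-m}z)\|}{\|Df^{-1}|E^u(f^{-m}p)\|}.$$
In these coordinates $f^{-1}$ is affine. The sets $X_p$ are the limit geometries of Sullivan [Su]; see also [MY].

Write $z^g$ for the continuation of $z\in K$. Let $\ell_{g,p}$ be the affine coordinate on $W^u_{\rm loc}(p^g)$, viewed as a function of $x$, with value $0$ and derivative $1$ at the left endpoint. The graph transform and the product above converge geometrically, together with their derivatives. This gives the following standard properties.

- The functions $\ell_{g,p}$ are uniformly $C^2$ bounded, and are Hölder in $p$.
- Along a smooth family $g_a$, both $p^{g_a}$ and $\ell_{g_a,p}\in C^2$ are $C^1$ in $a$. Their derivatives are continuous in $p$ and in the family.
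- If $g_a=\psi_a\circ g$, where $\psi_a$ is the flow of a vector field $\xi$, then
$$\big\|\partial_a\ell_{g_a,p}|_{a=0}\big\|_{C^2}\le C\|\xi\|_{C^4}.\tag{3.1}$$

### 3.2 A Uniform Covering Estimate

Fix $L$. Take a graph $\gamma$ across a rectangle, tangent to the horizontal cone, with second derivative at most $L$. Take a $C^2$ embedding $\varphi$ of its $x$-interval into $\mathbb R$, with $|\varphi''|\le L|\varphi'|$. We call
$$X=\varphi\big(x(\gamma\cap W^s_{\rm loc}(K_g))\big)$$
an *$s$-copy* for $g$. We write $X(W)$ for the part of $X$ coming from $P_W$. We define *$u$-copies* symmetrically.

By bounded distortion, $\operatorname{diam}X(W)\asymp|P_W|\operatorname{diam}X$, and $X(W)$ lies at distance at least $c\operatorname{diam}X(W)$ from the rest of $X$. When the length of $W$ tends to infinity and $g\to f$, the sets $X(W)$ approach the compact family of the $X_p$, uniformly, after rescaling to diameter one. This is the usual convergence to limit geometries: the images of $\gamma$ approach unstable manifolds, and the distortion of the inverse iterate approaches the product above.

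**Proposition 1.** *Let $s>\sigma(f)$. There are a neighbourhood of $f$ and a constant $C$, depending on $s$ and $L$, with the following property. If $X$ is an $s$-copy and $Y$ a $u$-copy for some $g$ in this neighbourhood, and $\zeta>0$, then the set $Z$ of points within $\zeta$ of both $X$ and $Y$ is covered by*
$$C\big(1+\zeta^{-1}\min(\operatorname{diam}X,\operatorname{diam}Y)\big)^s$$
*intervals of length $\zeta$.*

*Proof.* We use compactness, in the spirit of [F]. Let $\Delta$ be the smaller diameter. Consider an interval $J$ meeting $Z$, with $\zeta\le|J|\le c_1\Delta$, where $c_1$ is small.

By the separation property, the part of $X$ within $|J|$ of $J$ lies in a single $X(W)$ with diameter in $[|J|,C|J|]$. The same holds for $Y$, with some $Y(W')$. Rescale $J$ to $[0,1]$. If $c_1$ is small and $g$ is near $f$, the pair $(X(W),Y(W'))$ is then as close as we wish, in the Hausdorff metric, to a fixed compact family of pairs $(\alpha X_p,\alpha'Y_{p'})$ of affine images.

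For each pair in this family, the intersection has dimension less than $s$. So it has a finite cover by open intervals $J_i$ with $\sum|J_i|^s\le\frac12$. The same intervals cover the intersection of small neighbourhoods of the two sets. By compactness, finitely many such covers serve for the whole family.

We thus obtain $c_1,c_2>0$ such that, whenever $\zeta/c_2\le|J|\le c_1\Delta$, the set $Z\cap J$ is covered by intervals $J_i$ with
$$|J_i|\ge c_2|J|,\qquad\sum|J_i|^s\le\tfrac12|J|^s.$$

If $\zeta\ge c_1c_2\Delta$, the proposition is clear. Otherwise, cover $Z$ by boundedly many intervals of length $c_1\Delta$. Repeat the replacement above until all lengths are below $\zeta/c_2$. The final lengths are at least $\zeta$, and the sum of their $s$-th powers is at most $C\Delta^s$. $\square$

**Corollary 1.** *The function $\sigma$ is upper semicontinuous. In particular, (H5) is an open condition.*

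*Proof.* Affine images of the limit geometries of a nearby $g$ are copies, with a uniform $L$. So Proposition 1 gives $\sigma(g)\le s$. The transverse dimensions are continuous in $g$. $\square$

### 3.3 Generic Horseshoes

Write $D(g)=HD(K_g)$.

**Theorem 1.** *For $g$ in a residual subset of $\mathcal U$, one has $\sigma(g)\le\max(0,D(g)-1)$. The same holds among area-preserving diffeomorphisms.*

The idea is that an affine match between $k$ points of $X_p$ and $k$ points of $Y_{p'}$ imposes $k-2$ conditions, while the cost of choosing $p,p'$ does not depend on $k$.

Fix $k\ge3$. Let $\Omega_k$ be the locally compact space of tuples $\omega=(z_1,\dots,z_k;z'_1,\dots,z'_k)$ in $K$, where the $z_i$ are distinct points of one local unstable manifold and the $z'_i$ are distinct points of one local stable manifold.

Let $u_i(g,\omega)$ be the affine coordinate of $z_i^g$, normalized by $u_1=0$ and $u_2=1$. Define $u'_i$ in the same way, and put
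$$\Phi(g,\omega)=(u_i-u'_i)_{3\le i\le k}\in\mathbb R^{k-2}.$$
Given vector fields $\xi_3,\dots,\xi_k$, let $\psi_a$ be the time-one map of $\sum a_j\xi_j$. We call $(g,\omega)$ *free* if, for some choice of the $\xi_j$, the map $a\mapsto\Phi(\psi_a\circ g,\omega)$ has invertible derivative at $0$. This is an open condition. In the area-preserving case we allow only Hamiltonian fields.

**Lemma 2.** *Let $z_i\in W^u_{\rm loc}(p)$ and $z'_i\in W^s_{\rm loc}(p')$ form a tuple $\omega$. Suppose that, for each $j$:*

*(i) $z_j$ is not periodic, and is not on the orbit of any $z_i$ with $i\ne j$, nor of any $z'_i$;*

*(ii) for some $b>0$ and all large $m$, the distances from $z_j$ to $f^{-m}p$ and to $f^mp'$ are at least $m^{-b}$.*

*Then $(f,\omega)$ is free.*

*Proof.* Fix $j\ge3$. Choose $\xi$ supported in the ball of radius $\zeta$ about $z_j$, with $\|\xi\|_{C^l}\le C_l\zeta^{-l}$, such that $\xi(z_j)=e$ is a unit unstable vector. It can be taken Hamiltonian. We let $\zeta\to0$.

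Put $N=[\zeta^{-1/(2b)}]$ and $n=[\sqrt N]$. The points $f^{-m}z_i$ and $f^mz'_i$ are exponentially close to $f^{-m}p$ and $f^mp'$. By (i) and (ii), they avoid the support of $\xi$ for $1\le m\le N$, once $\zeta$ is small.

The velocity of the continuation of an orbit is the bounded solution of $\dot z(m)=Df\,\dot z(m-1)+\xi(f^mz)$, namely
$$\dot z(m)=\sum_{l\le m}Df^{m-l}\xi^s(f^lz)-\sum_{l>m}Df^{m-l}\xi^u(f^lz).$$
Hence, for some fixed $\theta<1$,
$$\dot z_i(-n)=Df^{-n}v_i+O(\theta^{N-n}),\qquad v_i=-\sum_{l\ge0}Df^{-l}\xi^u(f^lz_i).$$
By (i) and dominated convergence, $v_j\to-e$, and $v_i\to0$ for $i\ne j$.

Since the affine structures are invariant, we may compute the $u_i$ at time $-n$. There the mutual distances of the points are comparable, and lie between $C^{-n}$ and $C\theta^n$. The derivative of $u_i$ is a sum of three terms.

- The variation of the coordinate $\ell$ contributes $O(\theta^n\zeta^{-4})$. Indeed, $u_i$ is a ratio of increments of $\ell$, and by (3.1) the function $\partial_a\log\ell'$ oscillates by at most this amount between the points.
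- The errors $O(\theta^{N-n})$ contribute $O(C^n\theta^{N-n})$.
- The vectors $Df^{-n}v_i$ have the same effect as sliding the $z_i$ along $W^u(p)$ with velocities $v_i$.

The first two terms tend to zero. So $\dot u_j$ has a non-zero limit, and the other $\dot u_i$ tend to zero.

The same computation at time $+n$ applies to the $u'_i$, with sliding velocities $\sum_{l\le0}Df^{-l}\xi^s(f^lz'_i)$. These all tend to zero by (i). The Jacobian matrix of $\Phi$ therefore tends to an invertible diagonal matrix. $\square$

*Proof of Theorem 1.* We begin with a transversality count, a method which goes back to Kaufman [K].

Cover the free pairs by countably many products $\mathcal V\times\Omega'$, with $\mathcal V$ open and $\Omega'$ compact, on each of which one choice of vector fields works. If $\mathcal V$ is small, there is a number $D_{\mathcal V}\le\inf_{\mathcal V}D(g)+1/k$ with the following property. For each $\zeta$, the set $\Omega'$ splits into
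$$O(\zeta^{-kD_{\mathcal V}-C_1})$$
pieces, on which all $u_i(g,\cdot)$ and $u'_i(g,\cdot)$ oscillate by $O(\zeta)$, for every $g\in\mathcal V$. Here $C_1$ does not depend on $k$.

To obtain the pieces, prescribe a vertical cylinder of width at most $\zeta$ for each $z_i$, and a horizontal one for each $z'_i$. This gives $O(\zeta^{-kD_{\mathcal V}})$ choices. Then prescribe $C\log(1/\zeta)$ symbols of the common past of the $z_i$, and of the common future of the $z'_i$. This gives $O(\zeta^{-C_1})$ choices.

For $g\in\mathcal V$, consider the compact set
$$U(g)=\{(u_i(g,\omega))_{i\ge3}:\ \omega\in\Omega',\ \Phi(g,\omega)=0\}.$$
Put $e_{\mathcal V}=k\max(0,D_{\mathcal V}-1)+C_1+3$. Since $U(g)$ is upper semicontinuous, the $g$ for which its $e_{\mathcal V}$-dimensional Hausdorff content vanishes form a $G_\delta$ set.

This set is dense in $\mathcal V$. Indeed, fix $g$. On a small ball, the maps $a\mapsto\Phi(\psi_a\circ g,\omega)$ are bi-Lipschitz, uniformly in $\omega\in\Omega'$. A given piece therefore contains a zero of $\Phi$ only for a set of $a$ of measure $O(\zeta^{k-2})$. The integral over $a$ of the content of $U(\psi_a\circ g)$ is thus
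$$O(\zeta^{e_{\mathcal V}+k-2-kD_{\mathcal V}-C_1})=O(\zeta).$$
As $\zeta$ is arbitrary, this integral is zero.

It follows that, for $g$ in a residual set and every $k$, the vectors $(u_i)_{i\ge3}$ coming from free zeros of $\Phi(g,\cdot)$ form a set of dimension at most
$$k\max(0,D(g)-1)+C_1+4.\tag{3.2}$$

Take such a $g$, and suppose $HD(X_p\cap\alpha Y_{p'})>s>0$. By Frostman's lemma, the intersection carries a probability $\nu$ with $\nu(J)\le C|J|^s$ for all intervals $J$. Any $k$ distinct points of the intersection define a tuple $\omega$ with $\Phi(g,\omega)=0$.

For $\nu^k$-almost every choice, Lemma 2 applies to $g$. Its hypothesis (ii) holds with $b=2/s$, by Borel–Cantelli. Once the other points are fixed, hypothesis (i) excludes only countably many $z_j$. For the relation between $z_j$ and $z'_j$, note that each set $W^u_{\rm loc}(p)\cap W^s(g^lp')$ is countable.

Fix typical $z_1,z_2$. The set in (3.2) then carries an affine image of $\nu^{k-2}$, so its dimension is at least $(k-2)s$. Letting $k\to\infty$ gives $s\le\max(0,D(g)-1)$. $\square$

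*Proof of part (a) of the Main Theorem.* Openness is Corollary 1. Under (H4′), Theorem 1 shows that (H5) is dense in $\mathcal U$. Given a point of $\mathcal U_0$, take a nearby $g$ satisfying (H5). Restore the tangency by a small perturbation, Hamiltonian if required, supported near a point of $\mathcal O(q)$ outside the rectangles. This does not change $g$ on the rectangles, so (H5) is preserved. $\square$

## 4. Transfer to Parameter Space

In this section and in Subsection 5.1 we assume (H5). Choose $s,s'$ with
$$\max(\sigma(f),s/2)<s'<s<1-d_*.$$
Then choose $\kappa$ small and $\beta$ close to $1$, so that
$$\beta(d_*+2\kappa)\le1-s-2\kappa,\qquad\|P_u\|_{I_0},\ \|Q_s\|_{I_0}\le\varepsilon_0^{2(\beta-1)}.\tag{4.1}$$
The second requirement can be met because $n_s,n_u\asymp\log(1/\varepsilon_0)$.

**Proposition 2.** *Let $\widetilde I$ be regular, and let $(P,Q,n)\in\mathcal R(\widetilde I)$ be $\widetilde I$-bicritical. Then this element is $I$-bicritical for at most $|\widetilde I|^{-\tau(s+\kappa/2)}$ candidates $I\subset\widetilde I$.*

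The proof occupies the rest of the section. Put $\varepsilon=|\widetilde I|$ and $h=\varepsilon^{1+\tau}$. By regularity, $|P|,|Q|<\varepsilon^\beta\ll h$. In particular, $P\subset P_s$ and $Q\subset Q_u$.

Let $\mathcal B$ be the set of midpoints of the candidates to be counted, leaving out the rightmost candidate of $\widetilde I$. It is $h$-separated.

The letter $v$ will denote an $\widetilde I$-critical vertical strip in $P_s$, and $w$ an $\widetilde I$-critical horizontal strip in $Q_u$. We write $\|v\|,\|w\|$ for their maximal widths over $\widetilde I$, and set
$$D_v(t)=\delta(Q,v),\qquad D_w(t)=\delta(w,P).$$
By (F6) and (F3),
$$D_v'=1+O(\varepsilon_0^{1/2}),\qquad|D_{v'}-D_v|\le C\|v\|\quad\text{for }v'\subset v.\tag{4.2}$$

### 4.1 Witnesses of Criticality

**Lemma 3.** *For every $t\in\mathcal B$ there are strips $v(t),w(t)$, of maximal width less than $\varepsilon^\beta$, such that $|D_{v(t)}(t)|\le3h$ and $|D_{w(t)}(t)|\le3h$.*

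*Proof.* Let $I$ be the candidate with midpoint $t$. Starting from $P_s$, replace a strip by its children whenever it is $\widetilde I$-critical and has maximal width at least $\varepsilon^\beta$. By regularity, the corresponding element is not bicritical, so (F5) shows that we keep an $\widetilde I$-decomposition. The process ends, by (F1) and (F2).

Since $Q$ is $I$-critical, some final strip $P'$ is neither $I$-transverse to $Q$ nor $I$-separated from it.

Suppose that $P'$ is $\widetilde I$-transverse. In the corresponding decomposition of $Q_u$, some member $Q'$ meets $Q$, because $Q$ contains points of $W^u(\Lambda,\widehat R)$. The strips $Q,Q'$ are nested. If $Q'\pitchfork_{\widetilde I}P'$, then (F4) gives $Q\pitchfork_IP'$, a contradiction.

So $Q'$ and $P'$ are $\widetilde I$-separated. By (F3), $\delta_{LR}(Q,P')\le C\varepsilon^\beta$ at the right endpoint of $\widetilde I$. The interval $I$ lies at least $h$ to the left of that endpoint. So (F6) gives $\delta_{LR}(Q,P')<0$ on $I$, again a contradiction.

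Hence $P'$ is $\widetilde I$-critical, and its width is less than $\varepsilon^\beta$. Put $v(t)=P'$. If $D_{v(t)}\ge2h$ on $I$, then $Q\pitchfork_IP'$ by (F4). If $D_{v(t)}\le-h$ on $I$, the strips are $I$-separated by (F3). So $|D_{v(t)}|\le2h$ somewhere in $I$, and (4.2) concludes. The argument for $w(t)$ is symmetric. $\square$

Together with (4.2), the lemma gives
$$v(t)\subset v\ \Longrightarrow\ |D_v(t)|\le C(\|v\|+h),\tag{4.3}$$
and consequently
$$\#\{t\in\mathcal B:v(t)\subset v\}\le C(1+\|v\|/h).\tag{4.4}$$
The same holds for $w$.

**Lemma 4.** *For $t\in\mathcal B$, let $\hat v(t)$ be the largest strip $v\supset v(t)$ with $\|v\|\le\varepsilon$. Then $\hat v$ takes at most $C\log(1/\varepsilon)\,\varepsilon^{-c_0\eta}$ values. The same holds for the analogous strips $\hat w(t)$.*

*Proof.* Unless $\hat v(t)=P_s$, its parent $v$ has $\|v\|>\varepsilon$. By (4.2) and (4.3), $|D_v|\le C\|v\|$ on all of $\widetilde I$.

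Fix a parameter and a curve $y$ of $Q$. By (F3) and (F6), the values of $\Gamma(y,\cdot)$ on $v$ fill an interval of length $\asymp\|v\|$, lying within $C\|v\|$ of zero. Disjoint strips give disjoint intervals. By Lemma 1(ii), a nested chain contains only boundedly many strips of comparable width.

There are thus boundedly many such parents in each dyadic range of widths. Now apply (F2). $\square$

### 4.2 Counting in Two Trees

Let $\mathcal B(v,w)=\{t\in\mathcal B:\ v(t)\subset v,\ w(t)\subset w\}$, and give the pair $(v,w)$ the weight
$$E(v,w)=\big(\|v\|\,\|w\|/h^2\big)^{s/2}.$$

**Lemma 5.** *There is a constant $C_2$ such that, whenever $\|v\|,\|w\|\ge h$,*
$$\#\mathcal B(v,w)\le C_2\,\varepsilon^{-c_0\eta}E(v,w).$$

*Proof.* Only finitely many pairs have $\mathcal B(v,w)\ne\emptyset$. We argue by induction on these, starting from the thinnest.

A small constant $\rho$ will be fixed below, before $\varepsilon_0$. In this proof, constants which depend on $\rho$ are written $C_\rho$. By symmetry, suppose $\|w\|=a\|v\|$ with $a\le1$. Put $\lambda=\rho\|v\|$.

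If $\lambda<h$, then (4.4) gives $\#\mathcal B(v,w)\le C_\rho$, which suffices since $E(v,w)\ge1$. Assume now $\lambda\ge h$, and fix $t_0\in\mathcal B(v,w)$.

*Subdivision.* Consider the words $W$ which are minimal, under extension, subject to $|P_W|\le\lambda/\|v\|$ at $t_0$. The strips $v*W$ are the *main pieces* of $v$. The *side pieces* of $v$ are the non-simple children of the strips $v*W'$, where $W'$ is a proper initial part of such a word, possibly of length zero.

Subdivide $w$ symmetrically, at the same scale $\lambda$. If $\|w\|\le\lambda$, then $w$ is its own only piece.

Each strip has at most $C_\rho$ main pieces. Their widths are $\asymp\lambda$ for $v$, and $\asymp\min(\lambda,\|w\|)$ for $w$. The witnesses are much thinner than this, so each witness lies in a main piece or a side piece. We retain only pieces containing a witness; these are critical by (F5). Thus $\mathcal B(v,w)$ is the union of the sets $\mathcal B(v',w')$ over pairs of pieces.

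*Pieces thinner than $h$.* By (F2), there are at most $C_\rho\varepsilon^{-c_0\eta}$ pieces in all. By (4.4), those of maximal width less than $h$ account for at most $C_\rho\varepsilon^{-c_0\eta}$ points of $\mathcal B$.

*Pairs containing a side piece.* By Lemma 1(i), with exponent $s/2$, their total weight is at most $C_\rho\varepsilon_0^{s/8}E(v,w)$.

*Pairs of main pieces.* We work at the parameter $t_0$. Let $Q_v$ be the horizontal strip paired with $v$. Since $v\subset P_s$, this element has length at least $n_s$. So $|Q_v|\le\rho$ by (F1), if $\varepsilon_0$ is small.

Let $\gamma$ be one of the curves of $Q_v$. Let $\varphi=\Gamma(y,\cdot)$, for the pair $(Q,v)$ and a fixed $y$. By (F1) and (F3), these data define an $s$-copy $X$ for $g_{t_0}$, with a uniform $L$. By (F6), $\operatorname{diam}X\asymp\|v\|$.

The $x$-projection of $Q_v\cap P_W$ is an interval of length at most $C(|P_W|+|Q_v|)$. The strip $v*W$ lies between the two curves of $v$ labelled by its endpoints. By (F3), every point of $X(W)$ is therefore within
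$$C\|v\|(|P_W|+|Q_v|)+C|Q|\le C\lambda$$
of $-D_{v*W}(t_0)$. In the same way, the pair $(w,P)$ defines a $u$-copy $Y$ with $\operatorname{diam}Y\asymp\|w\|$.

Let $v',w'$ be main pieces, given by words $W,W''$, and let $t\in\mathcal B(v',w')$. By (4.2) and (4.3), $|t-t_0|\le C\|w\|$ and $|D_{v'}(t)|\le C\lambda$. If $\varepsilon_0^{1/2}\le\rho$, then (4.2) gives
$$t-t_0=-D_{v'}(t_0)+O(\lambda).$$
So $t-t_0$ is within $C\lambda$ of $X(W)$, and likewise of $Y(W'')$.

The sets $X(W)$ are $c\lambda$-separated from one another, and so are the sets $Y(W'')$. Proposition 1, with exponent $s'$, shows that at most $C(1+a/\rho)^{s'}$ pairs of main pieces have $\mathcal B(v',w')\ne\emptyset$. Their total weight, divided by $E(v,w)$, is at most
$$C(a/\rho)^{s'}(\rho^2/a)^{s/2}\le C\rho^{s-s'}\quad\text{if }a\ge\rho,\qquad C\rho^{s/2}\quad\text{if }a<\rho.$$
In the first case we used $s'\ge s/2$.

*Conclusion.* Choose $\rho$ so that both bounds are at most $\frac14$. Then choose $\varepsilon_0$ so that $C_\rho\varepsilon_0^{s/8}\le\frac14$. The induction hypothesis gives
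$$\#\mathcal B(v,w)\le C_\rho\varepsilon^{-c_0\eta}+\tfrac12C_2\varepsilon^{-c_0\eta}E(v,w).$$
This closes the induction if $C_2\ge2C_\rho$. $\square$

*Proof of Proposition 2.* Split $\mathcal B$ according to the pair $(\hat v(t),\hat w(t))$. Apply Lemma 5 to each pair, or (4.4) if one of the widths is less than $h$. With Lemma 4, we get
$$\#\mathcal B+1\le C\log^2(1/\varepsilon)\,\varepsilon^{-3c_0\eta}\,\varepsilon^{-\tau s}.$$
Since $\eta\ll\tau\kappa$, the proposition follows. $\square$

## 5. Parameter Selection

### 5.1 Abundance of Regular Parameters

**Theorem 2.** *Under (H1)–(H3) and (H5), there is $\chi>0$ such that, for small $\varepsilon_0$, the non-regular parameters in $I_0$ have measure at most $\varepsilon_0^{1+\chi}$.*

*Proof.* Put $d=d_s^0+2\kappa$ and
$$Z(I)=\sum_{(P,Q,n)\ I\text{-bicritical}}\|P\|_I^d.$$

*The starting interval.* For an $I_0$-bicritical word, $P$ meets $P_s$ and $Q$ meets $Q_u$. The words defining $P_s$ and $Q_u$ follow the two periodic orbits, so they have no letter in common. The bicritical word must therefore begin with the first and end with the second, without overlap. By (4.1),
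$$Z(I_0)\le C(\varepsilon_0\|P_u\|_{I_0})^d\le C\varepsilon_0^{(2\beta-1)d}<\varepsilon_0^{\beta d}.\tag{5.1}$$
With the symmetric estimate, this shows that $I_0$ is regular.

*The induction step.* Let $\widetilde I$ be regular, of length $\varepsilon$, and let $I\subset\widetilde I$ be a candidate. An $I$-bicritical element which already belongs to $\mathcal R(\widetilde I)$ is $\widetilde I$-bicritical, so Proposition 2 applies to it.

For a new $I$-bicritical element, take $(P_0,Q_0,n_0)$ from (F7). By (F5), $P_0$ is $\widetilde I$-critical, so $(P_0,Q_0,n_0)$ is $\widetilde I$-bicritical. By (F7) and Lemma 1(ii), the new elements attached to $P_0$ contribute at most
$$\|P_0\|_{\widetilde I}^d\ \varepsilon^{\kappa/2}\sum_{P\subset P_0}[P:P_0]^{d_s^0+\kappa}\le C\varepsilon^{\kappa/2}\|P_0\|_{\widetilde I}^d.$$
Since $\tau\ll\kappa$, we obtain
$$\sum_{I\subset\widetilde I}|I|\,Z(I)\le\big(\varepsilon^{\tau(1-s-\kappa/2)}+C\varepsilon^{\kappa/2}\big)|\widetilde I|\,Z(\widetilde I)\le\varepsilon^{\tau(1-s-\kappa)}|\widetilde I|\,Z(\widetilde I).\tag{5.2}$$

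*The discarded intervals.* Iterating (5.2), the sum of $|I|Z(I)$ over all candidates of level $m$ is at most $\varepsilon_0Z(I_0)(\varepsilon_m/\varepsilon_0)^{1-s-\kappa}$.

If regularity fails because of a wide vertical strip, then $Z(I)\ge\varepsilon_m^{\beta d}$. By (4.1) and (5.1), these candidates have total length at most
$$C\varepsilon_0^{1+(\beta-1)d}(\varepsilon_m/\varepsilon_0)^\kappa.$$
Horizontal strips are treated in the same way, with exponent $d_u^0+2\kappa$. The remainders of the subdivisions have total length at most $\varepsilon_0\sum_m\varepsilon_m^\tau$. Summing over $m$ proves the theorem. $\square$

### 5.2 The Size of the Critical Locus

From now on (H5) is not used. For a regular parameter $t\in\bigcap I_m$, put $\mathcal R=\bigcup\mathcal R(I_m)$. Call a strip *critical* if it is $I_m$-critical at every level where it is defined.

**Proposition 3.** *For almost every regular parameter,*
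$$\sum_{Q\ \rm critical}|Q|^{D-1+6\kappa}<\infty.\tag{5.3}$$

*Proof.* Put $d=d_u^0+2\kappa$. Let $Z'(I)$ be the sum of $\|Q\|_I^d$ over the $I$-critical strips with $\|Q\|_I\le|I|^{1+2\tau}$. It is finite by Lemma 1.

A strip of $\mathcal R(\widetilde I)$ which is counted in $Z'(I)$ is also counted in $Z'(\widetilde I)$, by (F5) and (F6). For a new strip, the symmetric form of (F7) provides a containing strip which belongs to an $\widetilde I$-bicritical element. That strip is counted in $Z'(\widetilde I)$, by regularity.

The proof of (5.2) now applies, with (F8) in place of Proposition 2. The sum of $|I|Z'(I)$ over level $m$ is therefore $O(\varepsilon_m^{1-d_s^0-\kappa})$ as $m\to\infty$. By Borel–Cantelli, almost every regular parameter satisfies $Z'(I_m)\le\varepsilon_m^{1-d_s^0-2\kappa}$ for large $m$.

Consider the critical strips with $\varepsilon_{m+1}^{1+3\tau}<|Q|\le\varepsilon_m^{1+3\tau}$. They belong to $\mathcal R(I_m)$, since the argument above shows that a critical strip created later has width less than $\varepsilon_m^\beta$. By (F6), they are counted in $Z'(I_m)$. For large $m$, their contribution to (5.3) is at most
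$$\varepsilon_m^{-(1+5\tau)(1-d_s^0-4\kappa)}Z'(I_m)\le\varepsilon_m^\kappa,$$
which is summable. $\square$

## 6. The Dimension of the Stable and Unstable Sets

### 6.1 The Exceptional Set

Fix a regular parameter, and write $g=g_t$, $\Lambda=\Lambda_g$. We use the results below from Section 10 and Subsections 11.2, 11.6–11.8 of [PY], together with (11.82). They are stated there for strongly regular parameters. Their proofs use only regularity and Sections 3–8; neither (H4) nor the inequalities (SR) enter them.

**(E1)** The decreasing intersections of vertical strips of $\mathcal R$ form a lamination contained in $W^s(\Lambda)$. It has Lipschitz holonomy and Hausdorff dimension $1+d_s$, where $d_s\to d_s^0$ as $\varepsilon_0\to0$. It carries a transverse Gibbs measure giving mass $\asymp|P|^{d_s}$ to each strip. This measure induces an ergodic $g$-invariant measure on $\Lambda$ with non-zero Lyapunov exponents.

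**(E2)** The set $W^s(\Lambda)$ is covered by the backward iterates of this lamination and of an *exceptional set* $\mathcal E^+$.

**(E3)** For each $k$, the set $\mathcal E^+$ is partitioned into sets $\mathcal E^+(P_0,\dots,P_k)$, and these partitions refine one another. Here the $F_j=(P_j,Q_j,n_j)$ are elements of $\mathcal R$ with $Q_j$ critical. The points of such a set follow $F_0,G,F_1,\dots,G,F_k$, with $G$ applied on $L_u$, and arrive in a subset of $Q_k$ of diameter at most $C|Q_k|^{(1-\eta)/2}$.

**(E4)** Put $\hat\beta=(1+\beta)/2$. For non-empty pieces, $|Q_1|\le\varepsilon_0^\beta$, and
$$\max(|P_{j+1}|,|Q_{j+1}|)\le|Q_j|^{\hat\beta}\qquad(j\ge1).$$
At most $C|Q_k|^{-C\eta}$ non-empty pieces have given first and last elements.

**Theorem 3.** *For a regular parameter satisfying (5.3),*
$$HD(\mathcal E^+)\le1+2(D-1)+14\kappa.$$

The covers in [MP] and [MPY] are obtained by pulling back small squares. We instead enclose each piece in a region whose area and perimeter we can estimate.

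### 6.2 Pulling Back Curves

Fix a large integer $r$, depending on $\kappa$ and $\beta$, before choosing $\varepsilon_0$. An *$r$-curve* is a map from $[0,1]$ to a coordinate plane whose derivatives of orders $1,\dots,r$ are bounded by $1$. The next lemma is Yomdin's one-dimensional argument [Y], applied to a whole affine-like iterate at once.

**Lemma 6.** *If $F=(P,Q,n)\in\mathcal R$ and $\gamma$ is an $r$-curve, then $F^{-1}(\gamma\cap Q)$ is covered by $C_r|Q|^{-1/r}$ $r$-curves.*

*Proof.* Fix $y_*$, and put
$$H(x,y)=\big(x,\ (y-B(y_*,x))/|Q|\big).$$
By Proposition 4 in Appendix A, the map $(y_0,x)\mapsto H(x,B(y_0,x))$ and its inverse are uniformly $C^r$ bounded. So $F^{-1}=\Psi\circ H$, where $\Psi$ is uniformly $C^r$ bounded on $H(Q)$. Extend $B(y_*,\cdot)$ to the line and $\Psi$ to the plane, with comparable bounds.

Let $\phi$ be the second coordinate of $H\circ\gamma$. Then $|\phi^{(r)}|\le C_r/|Q|$, and $|\phi|\le C$ wherever $\gamma$ lies in $Q$. Cut $[0,1]$ into $C_r|Q|^{-1/r}$ intervals, so that $|\phi^{(r)}|\le1$ once each is rescaled to $[0,1]$. On each, $\phi$ is within $1$ in $C^r$ of its Taylor polynomial $T$ of degree $r-1$.

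The set $\{|T|\le C+1\}$ has at most $r$ components. On each of them, rescaled to $[0,1]$, the polynomial $T$ is $C^r$ bounded, by equivalence of norms. So $H\circ\gamma$ and $\Psi\circ H\circ\gamma$ are $C^r$ bounded there. A further subdivision into $C_r$ parts gives $r$-curves. $\square$

### 6.3 Proof of Theorem 3

It suffices to treat each $\mathcal E^+(P_0)$ separately. Constants $C'$ may depend on $P_0$, $r$ and the parameter, but not on $k$.

Take a non-empty piece $\mathcal E^+(P_0,\dots,P_k)$, and put $\zeta=|Q_k|^{(1-\eta)/2}$. By (E3), its image in $Q_k$ has $x$-projection in an interval $J$ of length at most $C\zeta$. Define
$$S_k=F_k^{-1}(Q_k\cap\{x\in J\}),\qquad S_j=F_j^{-1}\big(Q_j\cap G^{-1}(L_s\cap S_{j+1})\big).$$
The compact set $S_0$ contains the piece.

*Area.* The Jacobian of $F_j^{-1}$ is $|A_x/B_y|\asymp|P_j|/|Q_j|$. By (E4),
$$\operatorname{Leb}(S_0)\le C\zeta|P_0|\prod_{j<k}\frac{C|P_{j+1}|}{|Q_j|}\le C'\zeta.\tag{6.1}$$

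*Perimeter.* Let $N_j$ be the number of $r$-curves needed to cover the boundary $\partial S_j$. By Proposition 4, $N_k\le C_r$. Moreover,
$$\partial S_j\subset\partial P_j\cup F_j^{-1}\Big(Q_j\cap G^{-1}\big(\partial L_s\cup(L_s\cap\partial S_{j+1})\big)\Big).$$
The map $G^{-1}$, and the arcs forming $\partial P_j$ and $\partial L_s$, are uniformly $C^r$ bounded. So Lemma 6 gives $N_j\le C_r|Q_j|^{-1/r}N_{j+1}$.

For $j\ge1$ we have $C_r\le|Q_j|^{-1/r}$, since $\varepsilon_0$ is small. Also $|Q_j|\ge|Q_k|^{\hat\beta^{j-k}}$, by (E4). Hence
$$N_0\le C'|Q_k|^{-2/(r(\hat\beta-1))}.\tag{6.2}$$
(In this subsection $N_0$ denotes this number of curves, not the length of the fold.)

*Covering.* A square of the $\zeta$-grid which meets $S_0$ either lies in $S_0$ or meets its boundary. By (6.1) and (6.2), the number of such squares is at most $C'\zeta^{-1}|Q_k|^{-2/(r(\hat\beta-1))}$.

Put $a=2(D-1)+14\kappa$. Summing over the pieces and using (E4), we obtain a cover of $\mathcal E^+(P_0)$ for which the sum of the $(1+a)$-th powers of the diameters is at most
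$$C'\sum_{Q_k}|Q_k|^{\frac{a(1-\eta)}2-C\eta-\frac2{r(\hat\beta-1)}}\le C'\sum_{Q_k}|Q_k|^{D-1+6\kappa}.$$
The last inequality holds for $r$ large and $\eta$ small.

The strips $Q_k$ are critical, and $|Q_k|\le\varepsilon_0^{\hat\beta^k}$. The right-hand side is thus bounded by a tail of (5.3), and tends to zero as $k\to\infty$. $\square$

### 6.4 Conclusion

We can now state part (b) of the Main Theorem in full.

**Theorem 4.** *Assume (H1)–(H3), (H4′), and one of (H4), (H5). For most $g\in\mathcal U_+$:*

*(i) the sets $W^s(\Lambda_g)$ and $W^u(\Lambda_g)$ contain Lipschitz laminations whose transverse dimensions $d_s(g),d_u(g)<1$ are close to $d_s^0,d_u^0$;*

*(ii) the Gibbs measures of these laminations induce ergodic invariant measures on $\Lambda_g$ with non-zero Lyapunov exponents;*

*(iii) $HD(W^s(\Lambda_g))=1+d_s(g)$ and $HD(W^u(\Lambda_g))=1+d_u(g)$, and the exceptional sets have strictly smaller dimension.*

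*In particular, both sets have zero area, and $\Lambda_g$ contains no attractor and no repellor.*

*Proof.* The proportion of regular parameters in $[\varepsilon_0,2\varepsilon_0]$ tends to one as $\varepsilon_0\to0$. Under (H5) this is Theorem 2, and under (H4) it is the outcome of [PY, Section 9]. Taking $\varepsilon_0=2^{-j}$ gives a set of density one at $0$. By Proposition 3, after removing a null set, (5.3) and its symmetric version hold on this set.

Assertions (i) and (ii) follow from (E1). Hypothesis (H4′) is equivalent to
$$2(D-1)<\min(d_s^0,d_u^0).$$
For $\kappa$ small, Theorem 3 therefore gives $HD(\mathcal E^+)<1+d_s$. With (E1) and (E2), this proves (iii) for the stable set. The unstable set is symmetric. $\square$

**Remark.** The strongly regular parameters of [PY] all satisfy (5.3), by (11.85) there. So, for small $\varepsilon_0$, the dimension formula holds at every one of them, throughout the region (H4).

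## Appendix A. Distortion of Higher Order

A remark in [PY, 11.3] mentions, without proof, that estimates of higher order are available. We prove the version that we need.

**Proposition 4.** *Fix $r$. If $\varepsilon_0$ is small, then for every element of $\mathcal R$ the partial derivatives of orders $1,\dots,r$ of*
$$A_y,\quad B_x,\quad\log|A_x|,\quad\log|B_y|\tag{A.1}$$
*are bounded by a constant independent of the element and of $\varepsilon_0$.*

*Proof.* For $\mathcal R(I_0)$, this is the classical $C^r$ distortion bound of a uniformly hyperbolic set. Let $M_r$ be that bound. We prove the bound $M_r+1$ by induction on the length.

By (F7), an element $F\notin\mathcal R(I_0)$ is a branch of $F_1\circ G\circ F_0$, with $F_0,F_1$ shorter. Put $\delta=\delta(Q_0,P_1)$. By (F4),
$$a:=|Q_0|/\delta\le C|Q_0|^\eta,\qquad b:=|P_1|/\delta\le C|P_1|^\eta.$$
Call a function of $(y,x)$ *flat* if each derivative involving $\partial_y$ is $O(a)$, and each derivative involving $\partial_x$ is $O(b)$. The implied constants may depend on $r$ and $M_r$.

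We recall the composition formulas from [PY, Appendix A]. Let $(x_u,y_u)$ and $(x_s,y_s)$ be the points before and after the fold. Then $A=A_0(y,x_u)$ and $B=B_1(y_s,x)$. The first point is a function of $(w,y)$, and the second of $(w,x)$, where the fold coordinate $w$ solves an equation $\Xi(w,y,x)=0$. The function $\Xi$ is called $C$ in [PY], and $|\Xi_w|\asymp\delta^{1/2}$ at the solution, by (7.65) there.

By the induction hypothesis, $\Xi$ and the coordinates of the two points are $C^{r+1}$ bounded functions of $(w,y,x)$. Their derivatives involving $\partial_y$ are $O(|Q_0|)$, and those involving $\partial_x$ are $O(|P_1|)$.

Near a solution $w_*$, write $w=w_*+\delta^{1/2}\hat w$ and $\widehat\Xi=\Xi/\delta$. At the solution, $|\widehat\Xi_{\hat w}|\asymp1$, and all derivatives of $\widehat\Xi$ up to order $r+1$ are bounded. Those involving $\partial_y$ are $O(a)$, and those involving $\partial_x$ are $O(b)$.

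Implicit differentiation shows that $\hat w$ is flat to order $r+1$. The same then holds for $w,x_u,y_u,x_s,y_s$. It follows that $\log|\Xi_w|$, $B_{0,x}(y,x_u)$ and $A_{1,y}(y_s,x)$ are flat to order $r$.

Formulas (A.39) and (A.42) of [PY] read
$$A_y=A_{0,y}+A_{0,x}\,\partial_yx_u,\qquad A_x=A_{0,x}A_{1,x}\,\Xi_w^{-1}J.$$
Here $J$ is a smooth function, bounded away from zero, of $w,y_u,x_s,B_{0,x},A_{1,y}$. The formulas for $B$ are symmetric. So each function $u$ in (A.1) has the form
$$u=u_0(y,x_u)+u_1(y_s,x)+(\text{flat to order }r),$$
where $u_i$ is either zero or the corresponding function for $F_i$.

Consequently, the mixed derivatives of $u$ are $O(a+b)$, which is less than $1$ for small $\varepsilon_0$. For the pure derivatives,
$$|\partial_y^ju|\le\sup|\partial_y^ju_0|+C_r|Q_0|^\eta.$$
Apply the same inequality to $F_0$, and continue until the first factor lies in $\mathcal R(I_0)$. The successive first factors have distinct lengths, all at least $n_u$. By (F1), the accumulated error is at most
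$$C_r\sum_{n\ge n_u}\exp(-\eta n^\gamma),$$
which is less than $1$ for small $\varepsilon_0$. The derivatives $\partial_x^ju$ are symmetric. $\square$
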